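\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{oss}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\large\textbf{FINITE-TIME BLOW-UP FOR TWO-DIMENSIONAL\\ CAHN-HILLIARD-NAVIER-STOKES SYSTEMS WITH\\ LOGARITHMIC POTENTIAL AND DEGENERATE MOBILITY}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Model H for incompressible binary fluids couples the Navier-Stokes equations with a Cahn-Hilliard equation. In two dimensions the logarithmic Flory-Huggins potential is known to keep solutions smooth and away from the pure phases if the mobility is constant. For the nonlocal model, global strong solutions exist for degenerate mobilities too. We show that the corresponding statement for the local model is false. Let the mobility be $(1-\varphi^2)^n$, where $n$ is any number slightly below $2$ or slightly above $3/2$. For every smooth bounded planar domain, every temperature and every smooth initial velocity, we construct a smooth, strictly mixed initial concentration whose solution reaches a pure phase in finite time, with no external force. The chemical potential and the second derivatives of the concentration blow up at a power rate. The singularity is described by new self-similar solutions of the thin-film equation, which touch zero more sharply than a paraboloid and for this reason overcome the entropy.
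\\[2mm]
\noindent\textbf{Keywords}: Navier-Stokes equations, Cahn-Hilliard equation, degenerate mobility, logarithmic potential, strong solutions, strict separation, self-similar blow-up.
\\[2mm]
\textbf{AMS Subject Classification 2020}: 35B44, 35C06, 35K65, 35Q35, 76T06.
\end{abstract}

\section{Introduction}
Diffuse interface theory describes the flow of two incompressible fluids by a velocity $u$ and an order parameter $\varphi\in[-1,1]$, whose extreme values represent the pure phases. For equal densities and constant viscosity $\nu>0$ one obtains model H (see \cite{HH}),
\begin{align}
&\varphi_t+u\cdot\nabla\varphi=\dv(m(\varphi)\nabla\mu),\label{sy1}\\
&\mu=-\Delta\varphi+F'(\varphi),\label{sy2}\\
&u_t-\nu\Delta u+(u\cdot\nabla)u+\nabla\pi=\mu\nabla\varphi,\qquad \dv u=0,\label{sy3}
\end{align}
which we consider in a bounded domain $\Omega\subset\R^2$, subject to
\begin{equation}
\partial_{\mathbf n}\varphi=\partial_{\mathbf n}\mu=0,\quad u=0\quad\mbox{on }\partial\Omega,\qquad
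u(0)=u_0,\quad\varphi(0)=\varphi_0.\label{sy4}
\end{equation}
The thermodynamically relevant potential $F$ contains the logarithmic entropy of mixing, and the relevant mobilities $m$ vanish at $\pm1$.

The first question about such a system is whether smooth data generate a global strong solution. This is tied to the strict separation property, namely to whether $\varphi$ stays away from $\pm1$. If $m$ is constant, both questions have a positive answer in two dimensions (see \cite{MZ,A,GMT}, and \cite{CGGG} for the Cahn-Hilliard equation with positive mobility). There is a parallel theory for the nonlocal system, in which \eqref{sy2} is replaced by
\begin{equation}
\mu=a_J\varphi-J*\varphi+F'(\varphi),\qquad a_J=J*1,\label{nonloc}
\end{equation}
the convolution being taken over $\Omega$. Frigeri, Grasselli and Krej\v{c}\'{\i} \cite{FGK} obtained its global strong solutions for regular potentials, and their theorem was extended in \cite{FGGS} to singular potentials and degenerate mobilities.

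For the local system with degenerate mobility, on the contrary, the global theory concerns weak solutions (cf. \cite{EG,B,ADG}). Propagation of regularity is recorded as an open problem in \cite{CGR}, even in the absence of flow. The approach to a pure phase has been studied numerically and by formal asymptotics in \cite{PM}, for a quartic potential. It is related to rupture for the thin-film equation
\begin{equation}
h_t+\dv(h^n\nabla\Delta h)=0.\label{tfe}
\end{equation}
In one dimension, rupture is impossible if $n\geq 7/2$ (see \cite{BBD}), is expected if $n<2$ (see \cite{BBDK,ABB} and the references in \cite{R}), and has just been proven for $0<n<1$ in \cite{R}. One-dimensional similarity solutions of the second kind are computed numerically in \cite{DDF}. These works on rupture do not deal with the logarithmic potential, which is a serious obstacle. Indeed, $F'(\varphi)\leq\mu$ at a maximum point of $\varphi$, so that the value $1$ cannot be reached unless $\mu$ blows up.

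Here we prove that this blow-up does occur. We take $m(s)=(1-s^2)^n$, with $n$ in an open set which contains a left neighborhood of $2$ and a right neighborhood of $3/2$. For any domain, temperature and smooth initial velocity, we find a strong solution to \eqref{sy1}--\eqref{sy4} which reaches a pure phase in finite time, and we describe its singularity (Theorem \ref{main}). Hence the two-dimensional theory of \cite{FGK,FGGS} has no general counterpart for the local model with degenerate mobility. We do not know of an earlier example in the literature in which separation is lost in finite time in the presence of the logarithmic potential. We stress that the exponents $n=1$ and $n=2$ are not covered.

The mechanism is as follows. Near $\varphi=1$ the function $h=2(1-\varphi)$ obeys \eqref{tfe}, to leading order, with the entropic term $\theta\dv(h^{n-1}\nabla h)$ on the right. If $h$ behaves like $|x|^2$, this term scales like the fourth order one. If $h$ behaves like $|x|^\beta$ with $\beta<2$, it is negligible. We construct self-similar solutions to \eqref{tfe} with such an exponent (Theorem \ref{prof}). As in the formal theory of \cite{BBDK,ABB}, they are close to a parabolic profile near the minimum. We show that the sign of $2-\beta$ is decided by an explicit phase. In two dimensions this phase is asymptotically that of a Hankel function as $n\to2$, and so it can always be adjusted. We then pass to the full system by using that the linearized flow is dissipative up to a compact perturbation, a device which is familiar in blow-up theory (cf., e.g., \cite{MRRS}).

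\section{Notation and known results}
Throughout, $\Omega\subset\R^2$ is a bounded domain with $C^\infty$ boundary, $\langle y\rangle=(1+|y|^2)^{1/2}$, and $D^j$ collects the space derivatives of order $j$. We fix $q=8$. The space $W^{j,1}_q$ consists of the functions with $j$ space derivatives and one time derivative in $L^q$. On a smooth cylinder, $W^{4,1}_q$ embeds into $C_tC^3_x$, and elements of $W^{2,1}_q$ are H\"older continuous together with their gradient. Our assumptions are the following.
\begin{description}
\item[(H1)] $m(s)=(1-s^2)^n$.
\item[(H2)] $F(s)=\frac\theta2\big((1+s)\log(1+s)+(1-s)\log(1-s)\big)+F_0(s)$, with $\theta\geq0$ and $F_0\in C^\infty([-1,1])$.
\item[(H3)] $u_0\in C^\infty(\overline\Omega)^2$, $\dv u_0=0$, and $u_0=0$ on $\partial\Omega$.
\end{description}
The Flory-Huggins potential corresponds to $\theta>0$ and $F_0(s)=-\theta_0s^2/2$.

We call a solution $[u,\varphi]$ to \eqref{sy1}--\eqref{sy4} \emph{strong} on $[0,T)$ if $u\in W^{2,1}_q$, $\varphi\in W^{4,1}_q$ and $\sup|\varphi|<1$ on $\Omega\times(0,T')$, for all $T'<T$. Strong solutions are smooth for $t>0$ by parabolic regularity. They are also unique, as one sees by testing the equations for the difference $[u,\varphi]$ of two of them by $u$ and $-\Delta\varphi$.

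We shall use the following linear results (see \cite{S1,DHP} for the first two and \cite{S2} for the third). Let $\mathcal Az=z_t+b_4\Delta^2z+\sum_{j\leq3}b_j\cdot D^jz$, where all the coefficients are bounded, $b_4$ is Lipschitz continuous and $\inf b_4>0$.
\begin{description}
\item[(P1)] If $Q_i=B_{i\rho}(x)\times(t-i\tau,t)$, $i=1,2$, then
$$\|z\|_{W^{4,1}_q(Q_1)}\leq C\big(\|\mathcal Az\|_{L^q(Q_2)}+\|z\|_{L^2(Q_2)}\big).$$
For smooth coefficients this applies to distributional solutions.
\item[(P2)] For $f\in L^q(\Omega\times(0,T))$, the problem $\mathcal Az=f$, $z(0)=0$, with $\partial_{\mathbf n}z=\partial_{\mathbf n}\Delta z=0$ on $\partial\Omega$, has a unique solution in $W^{4,1}_q$, and $\|z\|_{W^{4,1}_q}\leq C\|f\|_{L^q}$. For smooth coefficients, solutions to $\mathcal Az=0$ with these boundary conditions and any initial value are smooth on $\overline\Omega\times(0,T]$.
\item[(P3)] Under (H3), the Stokes problem with no-slip condition, initial value $u_0$ and force $f\in L^q(\Omega\times(0,1))$ has a unique solution, whose $W^{2,1}_q$ norm is at most $C(\|u_0\|_{C^2}+\|f\|_{L^q})$.
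\end{description}

We also need some properties of the Hankel function (see \cite[Chapter 10]{NIST}). Set
$$\Psi(X):=i\pi H^{(1)}_0(2\sqrt X),\qquad \Psi_1(X):=-X\Psi'(X).$$
Bessel's equation reads $\Psi_1'=\Psi$. For $X>0$ we have $|\im\Psi|\leq\pi$ and $\Psi_1\neq0$, and $\im\Psi\to\pi$ as $X\downarrow0$. Uniformly in $0\leq\arg X\leq\pi$,
\begin{align}
&\Psi=-\log X+O(1),\qquad\Psi_1\to1,&&X\to0,\label{han0}\\
&\Psi\sim\sqrt\pi X^{-1/4}e^{i(2\sqrt X+\pi/4)},\quad\Psi_1\sim\sqrt\pi X^{1/4}e^{i(2\sqrt X-\pi/4)},&&|X|\to\infty.\label{han1}
\end{align}
Since $\Psi(te^{i\pi})=2K_0(2\sqrt t)$ has Mellin transform $\Gamma^2$, a rotation of the contour gives
\begin{equation}
\int_{\arg X=\pi/4}\Psi(X)X^{k-1}dX=e^{i\pi k}\Gamma(k)^2,\qquad k>0.\label{mellin}
\end{equation}

Finally, we record a variant of the Poincar\'e-Miranda theorem.
\begin{lem}\label{mir}
Let $\mathcal C\subset\R^3$ be a product of compact intervals, $f_1\in C(\mathcal C)$, $\Sigma=\{f_1=0\}$ and $f_2,f_3\in C(\Sigma)$. Suppose that each $f_i$, where it is defined, is positive on one of the two faces orthogonal to the $i$-th axis and negative on the other. Then $f_2$ and $f_3$ have a common zero in $\Sigma$.
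\end{lem}
\begin{proof}
For $i=2,3$, use Tietze's theorem to extend $f_i$ first to its two faces, preserving the signs, and then to $\mathcal C$. The Poincar\'e-Miranda theorem gives a common zero of $f_1,f_2,f_3$.
\end{proof}

\section{Blow-up of strong solutions in two dimensions}
Our main result is the following.

\begin{thm}\label{main}
There is an open set $\mathcal I\subset(3/2,2)$, which contains an interval $(n_*,2)$ and, for each even integer $k_0\geq2$, an interval with left endpoint $2-1/k_0$, such that the following holds. For every $n\in\mathcal I$ there exist $\beta\in(3/2,2)$, $\alpha>0$ and a radial function $U\in C^\infty(\R^2)$, with $U>0$ and $\Delta U>0$, which have the property below.

Let (H1)--(H3) hold and let $x_0\in\Omega$. Then, for every sufficiently small $T>0$, there exists $\varphi_0\in C^\infty(\overline\Omega)$ with $\max|\varphi_0|<1$ such that \eqref{sy1}--\eqref{sy4} has a strong solution on $[0,T)$ with $\nabla u\in L^\infty(\Omega\times(0,T))$. Let $\bar x(t)$ be the trajectory of $u$ starting from $x_0$, and set
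$$\gamma=4-n\beta,\qquad\ell=(\gamma(T-t))^{1/\gamma},\qquad\varrho=(|x-\bar x(t)|^2+\ell^2)^{1/2}.$$
Then, in $\Omega\times(0,T)$,
\begin{align}
&C^{-1}\varrho^\beta\leq1-\varphi\leq C\varrho^\beta,\label{res1}\\
&\Big|D^j\Big(2(1-\varphi)-\ell^\beta U\Big(\frac{x-\bar x(t)}{\ell}\Big)\Big)\Big|\leq C\varrho^{\beta+\alpha-j},\qquad0\leq j\leq3.\label{res2}
\end{align}
In particular, as $t\uparrow T$,
\begin{equation}
\varphi(\bar x(t),t)\to1,\qquad\mu(\bar x(t),t)\sim-\Delta\varphi(\bar x(t),t)\sim\tfrac12\Delta U(0)\,\ell^{\beta-2}\to+\infty.\label{res3}
\end{equation}
\end{thm}

\begin{oss}
By \eqref{res1}, the pure phase is attained at one point only, and $\varphi(T)\notin W^{2,\infty}(\Omega)$. The exponent $\beta$ and the profile $U$ do not depend on the temperature $\theta$. The datum $\varphi_0$ is specially prepared, and we make no claim of stability. Our argument gives no explicit value for $n_*$ or for the lengths of the other intervals.
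\end{oss}

\begin{oss}
Regarded as independent of $x_3$, these are also solutions to the three-dimensional system in $\Omega\times(\R/\mathbb Z)$.
\end{oss}

The proof occupies Sections \ref{secprof} and \ref{secpde}. Before starting, we check that the nonlocal system with the same $m$ and $F$ cannot behave in this way (see \cite{LP,FGGS} for much finer results).

\begin{prop}
Let (H1)--(H3) hold with $n\geq0$ and $\theta>0$. Let $J\in C^2(\R^2)$ be even, with $F''+a_J>0$. Let $[u,\varphi]$ be a classical solution to \eqref{sy1}, \eqref{nonloc}, \eqref{sy3} on $\overline\Omega\times[0,T)$, $T<\infty$, with $|\varphi|<1$, and with $u=0$, $\partial_{\mathbf n}\mu=0$ on $\partial\Omega$. Then $\mu$ is bounded and $\sup|\varphi|<1$.
\end{prop}
\begin{proof}
Up to a gradient, $\mu\nabla\varphi$ equals the bounded field $\varphi\nabla J*\varphi-\frac12\varphi^2\nabla a_J$. Thus $u\in L^2(0,T;H^2(\Omega)^2)$ by the theory of the planar Navier-Stokes equations (see \cite{T}). The energy identity gives $m\nabla\mu\in L^2(\Omega\times(0,T))$. Hence the right hand side of
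\begin{align*}
&\mu_t+u\cdot\nabla\mu-(a_J+F''(\varphi))\dv(m\nabla\mu)\\
&\qquad=u\cdot(\varphi\nabla a_J-\nabla J*\varphi)-\nabla J*(m\nabla\mu-u\varphi)
\end{align*}
belongs to $L^1(0,T;L^\infty(\Omega))$. The maximum principle bounds $\mu$, and then \eqref{nonloc} bounds $F'(\varphi)$.
\end{proof}

\section{Self-similar profiles}\label{secprof}
In this section we construct $\mathcal I$, $\beta$ and $U$.

\begin{thm}\label{prof}
There is a set $\mathcal I$ as in Theorem \ref{main} such that, for every $n\in\mathcal I$, the equation
\begin{equation}
\dv(U^n\nabla\Delta U)+y\cdot\nabla U-\beta U=0\quad\mbox{in }\R^2\label{peq}
\end{equation}
has, for some $\beta\in(3/2,2)$, a smooth radial solution with $\Delta U>0$ and
\begin{equation}
U\geq C^{-1}\langle y\rangle^\beta,\qquad|D^jU|\leq C\langle y\rangle^{\beta-j},\quad0\leq j\leq4.\label{pbd}
\end{equation}
\end{thm}

\begin{oss}
Let $\beta=2(1-\eps)$. In the variables introduced below, the linearization of \eqref{peq} at a paraboloid is
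\begin{equation}
\mathcal TN:=(sN'')'+s^{-n}N=-\eps,\label{lin}
\end{equation}
and $\delta=N'(0)$ is essentially $U(0)$. Both $\delta$ and $\eps$ must be positive. For $n=1$ the solution $N=\delta s$ gives $\eps=-\delta$, which has the wrong sign. For $n=3/2$ the solution $N=\delta s-\frac83\delta s^{3/2}$ gives $\eps=\frac83\delta$.
\end{oss}

\begin{proof}
We shoot from the origin with three parameters and match at a large radius with the solutions which behave well at infinity. The argument has six steps.

\medskip
\textbf{Step 1. The shooting problem}

Set $p=\beta/2=1-\eps$, $s=|y|^2/\sqrt8$, $U(y)=H(s)$ and $K=(sH')'$. Then $\Delta U=\sqrt2K$, and \eqref{peq} becomes $(sH^nK')'=pH-sH'$. It suffices to solve
\begin{equation}
\begin{gathered}
(sN'')'+H^{-n}N=-\eps K,\qquad sK'=H^{-n}N,\\
p^2H=sK+sN''+pN'.
\end{gathered}\label{S}
\end{equation}
Indeed, on differentiating the last equation and using the other two, we find
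\begin{equation}
pH'=K+N''.\label{Hp}
\end{equation}
The last equation then reads $N'=pH-sH'$. Differentiating this and using \eqref{Hp} gives $K=(sH')'$.

We prescribe $N(0)=0$, $N'(0)=\delta>0$ and $K(0)=\kappa$, so that $H(0)=\delta/p$ and
\begin{equation}
N''(s)=-\frac1s\int_0^s(H^{-n}N+\eps K)\,d\sigma,\qquad K(s)=\kappa+\int_0^s\frac{N}{\sigma H^n}\,d\sigma.\label{volt}
\end{equation}
For $0\leq\eps\leq1/4$ this is a contraction for $(N'',K)$ in the continuous functions on a short interval. The solution depends continuously on the parameters. It is smooth up to $s=0$, since \eqref{volt} shows that $N',sN'',K$ are of class $C^{j+1}$ whenever they are of class $C^j$.

For $3/2\leq n<2$ we put
$$g=2-n,\quad k=1/g\geq2,\quad s_1=12^{3k},\quad I_k=k^{1-3k}\Gamma(k)\Gamma(2k),$$
$$a=1/100,\quad b=1-g-a,\quad c=\delta^g,\quad X=k^2c,\quad\omega(s)=1+s/\delta.$$
Stirling's formula gives $I_k\geq e^{-2k}$. By \eqref{han1} we can fix $X_0>1$ such that a continuous argument of $\Psi_1$ increases by at least $4\pi$ between $1$ and $X_0$. Let $E_0=2+\max_{[1,X_0]}|\Psi_1|$. We only consider parameters with
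\begin{equation}
\tfrac12\leq\kappa\leq2,\quad c\leq c_0,\quad X\leq X_0,\quad\eps=Eg\delta/I_k,\quad0\leq E\leq E_0,\label{adm}
\end{equation}
where $c_0$ is a small absolute constant. Unless otherwise stated, $C$ and the constants in $O(\cdot)$ are absolute in this proof; in particular, they do not depend on $k$. Since $\delta\leq c_0^k$, we may assume for each of the finitely many constants $C$ we meet that
\begin{equation}
e^{Ck}\leq\delta^{-a}.\label{absorb}
\end{equation}
For instance,
\begin{equation}
\eps\leq\delta^{1-a}/(2s_1)\leq c\,\omega(s)^{-b}\leq\delta^{1-a}s^{-b},\qquad0<s\leq s_1.\label{epsb}
\end{equation}

\medskip
\textbf{Step 2. Estimates on $[0,s_1]$}

Consider an interval $[0,\bar s]\subset[0,s_1]$ on which $H\geq(\delta+s)/4$ and $|K|\leq4$. Let $W(s)=\max_{[0,s]}|N'|$. As $|N|\leq sW$, we infer from \eqref{volt} that
$$W(s)\leq\delta+4\eps s+16\int_0^s\frac{dr}r\int_0^r\sigma^{g-1}W(\sigma)\,d\sigma.$$
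By iteration,
$$\frac{W(s)}\delta\leq\Big(1+\frac{4\eps s}\delta\Big)\sum_{j\geq0}\frac{(16k^2s^g)^j}{(j!)^2}\leq\Big(1+\frac{4\eps s}\delta\Big)e^{8ks^{g/2}}.$$
The logarithm of the last expression is an increasing convex function of $\log s$. It is at most $C$ at $s=\delta$, because $X\leq X_0$, and at most $Ck\leq a\log(s_1/\delta)$ at $s=s_1$. Therefore
\begin{equation}
|N|/s+|N'|\leq C\delta\omega^a.\label{e1}
\end{equation}
It follows that $|K'|\leq Cc\,\delta^{-1}\omega^{-1-b}$. We have $0.49\leq b\leq0.99$ and $\int_0^s\omega^{-b}\leq s\,\omega(s)^{-b}/(1-b)$. Thus \eqref{volt} and \eqref{epsb} yield
\begin{equation}
|N''(s)|+|K(s)-K(s')|\leq Cc\,\omega(s)^{-b},\qquad s\leq s'\leq\bar s.\label{e2}
\end{equation}
By \eqref{Hp}, both $K$ and $H'$ equal $\kappa+O(c)$. For small $c_0$ this strictly improves the two assumed bounds. Hence the solution exists on $[0,s_1]$, satisfies \eqref{e1} and \eqref{e2} there, and
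\begin{equation}
f_1:=H(s_1)/s_1-1=\kappa-1+O(c).\label{f1}
\end{equation}

From now on the parameters lie in the set $\Sigma$ where $f_1=0$. By \eqref{e1}, $|N'(s_1)|/s_1\leq Cc\,\omega(s_1)^{-b}$. The last equation in \eqref{S}, with \eqref{epsb} and \eqref{e2}, then gives the same bound for $|K(s_1)-1|$. Consequently, on $[0,s_1]$,
\begin{align}
&|K-1|+|N''|+|H'-1|\leq Cc\,\omega^{-b},\label{e3}\\
&|N-\delta s|\leq Ccs^2,\qquad|H-\delta-s|\leq Cc\delta\omega^{g+a}\leq C\delta\omega^a.\label{e4}
\end{align}
In the last inequality we used $c\,\omega^g=(\delta+s)^g\leq C$. From \eqref{e1} and \eqref{e4} we obtain
\begin{equation}
|(s^{-n}-H^{-n})N|\leq Cc\,\omega^{2a-n},\qquad\delta\leq s\leq s_1.\label{e5}
\end{equation}

\medskip
\textbf{Step 3. Solutions of power growth at infinity}

A dot will denote $s\,d/ds$. For $s\geq s_1$ set
$$\zeta=(s^2H^{-n})^{1/3},\qquad w=\frac1K\Big(\frac{\zeta^3N}{s^2},\frac{\zeta^2N'}s,\zeta N''\Big).$$
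Note that $\zeta(s_1)=12$. From \eqref{S} and \eqref{Hp} we compute
\begin{align}
&\dot K=w_1K,\qquad p^2H=sK(1+w_3/\zeta+pw_2/\zeta^2),\label{KH}\\
&\dot\zeta=\frac G3\zeta,\qquad G:=2-np\,\frac{1+w_3/\zeta}{1+w_3/\zeta+pw_2/\zeta^2},\nonumber\\
&\dot w=\zeta B(w+\eps e_1)+(A(G)-w_1)w,\label{weq}
\end{align}
where $Bw=(w_2,w_3,-w_1)$ and $A(G)=\operatorname{diag}(G-2,\frac23G-1,\frac13G-1)$. For small $w$ and $\zeta\geq12$ we have $|G-g|\leq C(|w|+\eps)$ and $|\partial_wG|\leq C$. So, as long as $k(|w|+\eps)$ is small, $G\in[g/2,2g]$ and we can take $\xi=3k\zeta\geq\xi_1:=36k$ as independent variable. Since $\dot\xi=\zeta G/g$, we get
\begin{equation}
\frac{dw}{d\xi}=\big(B+\zeta^{-1}A(g)\big)w-\eps e_3+R,\label{xieq}
\end{equation}
with $|R|\leq Ck(|w|+\eps)^2$ and $|\partial_wR|\leq Ck(|w|+\eps)$. If $R$ is dropped, this is precisely the linear equation \eqref{lin}, written for
\begin{equation}
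w=(\zeta^3N/s^2,\zeta^2N'/s,\zeta N''),\qquad\zeta=s^{g/3}.\label{linvar}
\end{equation}

The matrix $B$ is orthogonal, with eigenvalues $-1$ and $e^{\pm i\pi/3}$. Let $\Pi$ be the orthogonal projection onto the eigenspace of $-1$. Given $v$ in this eigenspace and a bounded $f$, the equation $dw/d\xi=Bw+f$ has exactly one bounded solution on $[\xi_1,\infty)$ with $\Pi w(\xi_1)=v$, namely
\begin{equation}
w(\xi)=e^{\xi_1-\xi}v+\int_{\xi_1}^\xi e^{r-\xi}\Pi f\,dr-\int_\xi^\infty e^{(\xi-r)B}(I-\Pi)f\,dr.\label{green}
\end{equation}
Thus $\|w\|_\infty\leq|v|+3\|f\|_\infty$. As $|\zeta^{-1}A(g)|\leq1/6$, the same is true for the matrix $B+\zeta^{-1}A(g)$, with the bound $2|v|+6\|f\|_\infty$. Denote by $w^0$ the solution obtained in this way for $f=-\eps e_3$. If $k(|v|+\eps)$ is small, the contraction principle gives a solution $w^*$ to \eqref{xieq}, continuous with respect to $(v,\eps)$, such that
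\begin{equation}
\begin{gathered}
\Pi w^*(\xi_1)=v,\qquad\|w^*\|_\infty\leq C(|v|+\eps),\\
\|w^*-w^0\|_\infty\leq Ck(|v|+\eps)^2.
\end{gathered}\label{wstar}
\end{equation}

Let $w^{\rm in}$ be the value of $w$ at $s_1$ for the solution of Step 2. By \eqref{epsb}, \eqref{e1} and \eqref{e3},
\begin{equation}
|w^{\rm in}|+\eps+|K(s_1)-1|\leq C\delta^{1-a}.\label{win}
\end{equation}
We can therefore choose $v=\Pi w^{\rm in}$. We claim that the theorem holds for a given $n$ as soon as
\begin{equation}
w^{\rm in}=w^*(\xi_1)\quad\mbox{and}\quad\eps>0\label{match}
\end{equation}
at some point of $\Sigma$.

In proving the claim we allow constants to depend on all the parameters. By uniqueness $w=w^*$, and \eqref{KH} shows that the solution is global, with $K,H>0$. Let $d\tau=\zeta\,ds/s$. By \eqref{weq}, the bounded function $\tilde w=w+\eps e_1$ satisfies $d\tilde w/d\tau=B\tilde w+O(1/\zeta)$, while $d\zeta/d\tau=G/3$ lies between two positive constants. Formula \eqref{green} then gives $\tilde w=O(1/\zeta)$. Since $\zeta\geq(s/s_1)^{g/6}$, we deduce from \eqref{KH} that $s^\eps K$ and $s^{-p}H$ have finite positive limits at infinity. Moreover $|\dot H|\leq CH$, $|\dot K|\leq CK$ and
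$$\ddot K=s(H^{-n}N)'=\zeta w_2K-n\dot H\dot K/H=O(K).$$
Recalling that $K=(sH')'$, we get $|s^jH^{(j)}|\leq Cs^p$ for $j\leq4$ and $s\geq1$. This proves \eqref{pbd}, and the claim.

\medskip
\textbf{Step 4. A solution to the adjoint equation}

Let $\mathbb E$ denote integration over $r\in(0,\infty)$ with respect to the probability measure $r^{k-1}e^{-r}dr/\Gamma(k)$. Then $r/k$ has mean $1$ and variance $1/k$, and $\mathbb E(k/r)\leq2$. Define
$$\Phi(s):=\mathbb E\,\Psi(k^3s^g/r).$$
Omitting the argument $k^3s^g/r$, we have $\dot\Phi=-g\,\mathbb E\Psi_1$ and $\ddot\Phi=-s^g\,\mathbb E(k\Psi/r)$. One more differentiation and an integration by parts give
$$\dddot\Phi-\ddot\Phi=\frac{s^g}{\Gamma(k)}\int_0^\infty\partial_r(r^{k-1}\Psi)\,e^{-r}dr=s^g\Phi,$$
that is, $(s\Phi')''=s^{-n}\Phi$. Hence, for every smooth $N$, the expression
$$[N,\Phi]:=sN''\Phi-N'\dot\Phi+s^{-1}N\ddot\Phi$$
satisfies
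\begin{equation}
[N,\Phi]'=\Phi\,\mathcal TN.\label{lagr}
\end{equation}
From \eqref{han0} and \eqref{han1} we obtain
\begin{equation}
|\Phi|+s^{-g}|\ddot\Phi|\leq C\Big(1+\log_+\frac1{k^2s^g}\Big),\qquad|\dot\Phi|\leq Cg(1+k^2s^g).\label{phib}
\end{equation}
Also $|\im\Phi|\leq\pi$ and, as $s\downarrow0$,
\begin{equation}
\dot\Phi\to-g,\qquad\re\Phi\to+\infty,\qquad\im\Phi\to\pi,\label{phi0}
\end{equation}
locally uniformly in $k$.

By Cauchy's theorem we may integrate in $r$ along the ray $\arg r=-\pi/4$. On this ray $e^{-r}$ still decays exponentially, and by \eqref{han1} $\Psi$ and $\Psi_1$ decay exponentially in $(k^3s^g/|r|)^{1/2}$. Hence $\Phi,\dot\Phi,\ddot\Phi$ decay faster than any power as $s\to\infty$. On the same ray, Fubini's theorem and \eqref{mellin} give
\begin{equation}
\int_0^\infty\Phi\,ds=k^{1-3k}e^{i\pi k}\Gamma(k)^2\,\mathbb E(r^k)=I_ke^{i\pi k}.\label{intphi}
\end{equation}

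\medskip
\textbf{Step 5. The matching equation}

Define the real linear map $\Lambda:\R^3\to\mathbb C$ by $\Lambda w=[N,\Phi](s_1)$, where $w$ and $(N,N',N'')$ are related by \eqref{linvar} at $s=s_1$. By \eqref{phib}, $|\Lambda|\leq e^{Ck}$. By \eqref{phi0}, $\re\Phi$ and $\im\Phi$ are independent solutions to a linear third order equation, so that $\Lambda$ has rank two. The function $N$ associated with $w^0$ grows at most polynomially, together with two derivatives. Thus \eqref{lagr} yields
\begin{equation}
\Lambda w^0(\xi_1)=\eps\int_{s_1}^\infty\Phi\,ds.\label{Lw0}
\end{equation}
Taking $\eps=0$ and arbitrary $v$, we see that $\Pi$ is injective on the line $\ker\Lambda$. Therefore the equality in \eqref{match} is equivalent to the vanishing of
$$\mathcal D:=\Lambda\big(w^{\rm in}-w^*(\xi_1)\big),$$
which is a continuous function on $\Sigma$.

On account of \eqref{wstar}, \eqref{win}, \eqref{Lw0} and \eqref{absorb}, the solution of Step 2 satisfies
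$$\mathcal D=[N,\Phi](s_1)-\eps\int_{s_1}^\infty\Phi\,ds+O(\delta^{2-3a}).$$
We now integrate \eqref{lagr} over $(0,s_1)$. We have $[N,\Phi](0+)=g\delta$ and $\mathcal TN=-\eps K+(s^{-n}-H^{-n})N$. Moreover, by \eqref{e3}, \eqref{epsb} and \eqref{phib},
$$\eps\int_0^{s_1}|K-1||\Phi|\,ds\leq C\delta^{2-2a}\int_0^{s_1}s^{-b}\Big(1+\log_+\frac1s\Big)ds\leq C\delta^{2-3a}.$$
Using \eqref{intphi}, the definition of $E$ and $k\leq\delta^{-a}$, we conclude that
\begin{equation}
\frac{\mathcal D}{g\delta}=\mathcal M-Ee^{i\pi k}+O(\delta^{1-4a}),\label{D}
\end{equation}
where
$$\mathcal M:=1+\frac1{g\delta}\int_0^{s_1}(s^{-n}-H^{-n})N\Phi\,ds.$$

\medskip
\textbf{Step 6. Solution of the matching equation}

By \eqref{f1}, $f_1$ has opposite signs for $\kappa=1/2$ and $\kappa=2$. It remains to choose intervals for $c$ and $E$ to which Lemma \ref{mir} applies.

\emph{(a) The case of $n$ close to $2$.} Let $X\in[1,X_0]$. Then $c=g^2X\leq c_0$ for large $k$, and $|\Phi|\leq C(1+\log_+(\delta/s))$. On $(0,\delta)$, estimates \eqref{e1} and \eqref{e4} give $(s^{-n}-H^{-n})N=\delta s^{g-1}+O(c)$. On $(\delta,s_1)$ we use \eqref{e5}. Since $\int_0^Y\Psi=\Psi_1(Y)-1$, we find
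$$\mathcal M=1+k\int_0^\delta s^{g-1}\Phi\,ds+O(kc)=\mathbb E\Big(\frac rk\,\Psi_1\Big(\frac{kX}r\Big)\Big)+O(g).$$
As $k\to\infty$ we have $r/k\to1$ in mean square, and the integrand is bounded by $C(1+r/k)$. Hence, uniformly on $\Sigma$,
\begin{equation}
e^{-i\pi k}\frac{\mathcal D}{g\delta}=e^{-i\pi k}\Psi_1(X)-E+o(1).\label{Da}
\end{equation}
By the choice of $X_0$, for every $k$ there is an interval $[X_-,X_+]\subset[1,X_0]$ on which the argument of $e^{-i\pi k}\Psi_1$ stays in $[-\pi/4,\pi/4]$ and equals $\pm\pi/4$ at $X_\pm$. Recall that $\min_{[1,X_0]}|\Psi_1|>0$. So, for all sufficiently large real $k$, the imaginary part of \eqref{Da} has the sign $\pm$ at $X_\pm$, and the real part is positive at $E=0$ and negative at $E=E_0$. Lemma \ref{mir} gives a zero of $\mathcal D$ in $\Sigma$, at which necessarily $E>0$. Thus \eqref{match} holds.

\emph{(b) The case of $n$ slightly above $2-1/k_0$.} Fix an even $k_0\geq2$, on which constants may now depend. Let
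$$k=k_0+\sigma,\qquad c=\sigma g^2(1-g)t,\qquad t\in[\tfrac14,4],\qquad E\in[\tfrac12,2].$$
Then \eqref{adm} holds for small $\sigma>0$. The substitution $s=\delta r$ gives
$$\mathcal M=1+\frac cg\int_0^{s_1/\delta}\Big(r^{-n}-\Big(\frac H\delta\Big)^{-n}\Big)\frac N{\delta^2}\,\Phi(\delta r)\,dr.$$
By \eqref{e1} and \eqref{e5}, the factor of $\Phi$ is bounded by $C\min\{r^{1-n},r^{2a-n}\}$. By \eqref{e4}, it differs from $r(r^{-n}-(1+r)^{-n})$ by $o(1)$ for each $r>0$, as $\sigma\downarrow0$. An elementary computation shows that
$$\int_0^\infty r\big(r^{-n}-(1+r)^{-n}\big)dr=\frac1{g(1-g)}.$$
Therefore \eqref{phib} gives $\re\mathcal M=1+O(c|\log c|)$, while \eqref{phi0} and dominated convergence give $\im\mathcal M=\pi\sigma t+o(\sigma)$. Since $k\geq2$, we also have $\delta^{1-4a}=o(\sigma)$. As $e^{i\pi k}=e^{i\pi\sigma}$, formula \eqref{D} becomes
$$\frac{\mathcal D}{g\delta}=\big(1-E+o(1)\big)+i\pi\sigma\big(t-E+o(1)\big),$$
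uniformly on $\Sigma$, with real remainders. For all small $\sigma>0$, Lemma \ref{mir} applies in the variables $(\kappa,t,E)$ and yields \eqref{match}.

We let $\mathcal I$ be the union of the open intervals of exponents found in (a) and (b).
\end{proof}

\section{Linear estimates and proof of the main result}\label{secpde}
Fix $n\in\mathcal I$ and $\beta,U$ as in Theorem \ref{prof}. Constants may now depend on them. Note that $0<\gamma<2$. We translate the variables so that $x_0=0$ and the blow-up time is $0$. For $t<0$ set
$$\ell=(-\gamma t)^{1/\gamma},\qquad\varrho=(|x|^2+\ell^2)^{1/2},\qquad h_*(x,t)=\ell^\beta U(x/\ell).$$
By \eqref{peq} and \eqref{pbd}, $h_*$ solves \eqref{tfe} and satisfies
\begin{equation}
h_*\geq C^{-1}\varrho^\beta,\qquad|D^jh_*|\leq C\varrho^{\beta-j}\quad(j\leq4),\qquad|\partial_th_*|\leq C\varrho^{\beta-\gamma}.\label{hb}
\end{equation}
The linearization of \eqref{tfe} at a positive function $h$ is
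$$\mathcal L_hz:=z_t+\dv(h^n\nabla\Delta z+nh^{n-1}z\nabla\Delta h).$$
For an open set $Q\subset\R^2\times(-\infty,0)$ and $\lambda\in\R$ we introduce the norms
\begin{align*}
&|f|_{\lambda,Q}:=\sup_{R>0}R^{-\lambda}\Big(R^{-2-\gamma}\iint_{Q\cap\{R<\varrho<2R\}}|f|^q\Big)^{1/q},\\
&\|z\|_{\lambda,Q}:=|z_t|_{\lambda-\gamma,Q}+\sum_{j=0}^4|D^jz|_{\lambda-j,Q},
\end{align*}
and we omit $Q$ when it is the whole half-space. These norms and $\mathcal L_{h_*}$ are homogeneous under the scaling $(x,t)\mapsto(Rx,R^\gamma t)$. We put
$$\alpha_0:=\min\{2-\beta,\gamma/2\}>0.$$
In the next two lemmas no initial condition is imposed. This is how the unstable modes are eliminated.

\begin{lem}\label{plane}
There exist $\alpha\in(0,\alpha_0)$ and a linear map $f\mapsto z$ such that $\mathcal L_{h_*}z=f$ in $\R^2\times(-\infty,0)$ and $\|z\|_\lambda\leq C|f|_{\lambda-\gamma}$, where $\lambda=\beta+\alpha$.
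\end{lem}
\begin{proof}
Let $\lambda_*=\beta+\gamma/2$ and $\varpi=\varrho^{-2\lambda_*-2}$. Define $t_j$, $j\in\mathbb Z$, by $\ell(t_j)=e^{-j}$. Set
$$\mathcal H=L^2(\R^2,\langle x\rangle^{-2\lambda_*-2}dx),\qquad\mathcal V=\{z\in\mathcal H:\langle x\rangle^{i-\gamma/2}D^iz\in\mathcal H,\ i=1,2\}.$$
On $[t_0,t_1]$ the functions $\varrho$ and $\langle x\rangle$ are comparable. Testing the spatial part of $\mathcal L_{h_*}z$ by $\psi\varpi$ produces the form
$$\mathfrak a(z,\psi)=\int\Delta z\,\dv\big(h_*^n\nabla(\psi\varpi)\big)-n\int h_*^{n-1}z\,\nabla\Delta h_*\cdot\nabla(\psi\varpi),$$
which is bounded on $\mathcal V$ by \eqref{hb}. Write $n_i^2=\int\varrho^{2i-\gamma}|D^iz|^2\varpi$ and $d^2=\int\varrho^{4-\gamma}|\Delta z|^2\varpi$. Then
$$\mathfrak a(z,z)\geq C^{-1}d^2-C(d+n_0)(n_1+n_0).$$
Integration by parts gives $n_1^2\leq Cn_0(d+n_0)$ and $n_2^2\leq C(d^2+n_1^2)$. Hence $\mathfrak a(z,z)\geq C^{-1}(n_1^2+n_2^2)-Cn_0^2$. By Lions' theorem (see \cite[Chapter 3]{LM}), the Cauchy problem on $[t_0,t_1]$ with datum in $\mathcal H$ and source in $L^2(t_0,t_1;\mathcal H)$ is well posed in $L^2(\mathcal V)\cap H^1(\mathcal V')\subset C(\mathcal H)$.

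Let $z$ solve $\mathcal L_{h_*}z=0$ with $z(t_0)=Z$, and set $SZ=z(e^{-1}\cdot,t_1)$. Since $\gamma<2$, we have $|\varpi_t|\leq C\varrho^{-\gamma}\varpi$. Thus $\frac d{dt}\int z^2\varpi\leq Cn_0^2$, whence
$$e^{2\lambda_*}\|SZ\|_{\mathcal H}^2\leq\|Z\|_{\mathcal H}^2+C\|\langle x\rangle^{-\gamma/2}z\|^2_{L^2(t_0,t_1;\mathcal H)}.$$
The map $Z\mapsto\langle x\rangle^{-\gamma/2}z\in L^2(t_0,t_1;\mathcal H)$ is compact, by the Aubin-Lions lemma on balls and the decay of the factor. Its norm is therefore arbitrarily small on suitable closed subspaces of finite codimension. It follows that the essential norm of $S$ is at most $e^{-\lambda_*}$, so that the spectrum outside the closed disc of this radius is countable. We choose $\alpha\in(0,\alpha_0)$ such that the circle of radius $e^{-\lambda}$ does not meet the spectrum. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for its interior and exterior.

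Now let $|f|_{\lambda-\gamma}\leq1$. By H\"older's inequality on the sets $\{2^i<\varrho<2^{i+1}\}$,
$$\|f\|^2_{L^2(t_0,t_1;\mathcal H)}\leq C\sum_{i\geq-2}2^{i(2\lambda-\gamma-2\lambda_*)}\leq C.$$
By scaling, solving $\mathcal L_{h_*}z=f$ for all $t<0$ amounts to solving $Z_{j+1}=SZ_j+F_j$ for $Z_j=z(e^{-j}\cdot,t_j)$, where $F_j$ depends linearly on $f$ and $\|F_j\|_{\mathcal H}\leq Ce^{-j\lambda}$. We take
$$Z_j=\sum_{i<j}S^{j-1-i}\Pi_-F_i-\sum_{i\geq j}S^{j-1-i}\Pi_+F_i,$$
with the negative powers understood on the range of $\Pi_+$. Then $\|Z_j\|_{\mathcal H}\leq Ce^{-j\lambda}$, and so $\int z^2\varpi\,dx\leq C\ell^{2\lambda-2\lambda_*}=C\ell^{2\alpha-\gamma}$ for all $t<0$. As $|dt|=\ell^{\gamma-1}d\ell$, we get
$$\iint_{\{\varrho<R\}}z^2\leq CR^{2\lambda_*+2}\int_0^R\ell^{2\alpha-1}d\ell\leq CR^{2\lambda+2+\gamma}.$$
By \eqref{hb}, (P1) applies with uniform constants in $\{1/2<\varrho<4\}$, up to $t=0$. It bounds $z$ in $W^{4,1}_q(\{1<\varrho<2\})$. Scaling gives $\|z\|_\lambda\leq C$.
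\end{proof}

In terms of $h=2(1-\varphi)$, equations \eqref{sy1}, \eqref{sy2} and their boundary conditions read
\begin{align}
&h_t+u\cdot\nabla h+\dv\big(M(h)\nabla\Delta h-h^{n-1}P(h)\nabla h\big)=0,\label{heq}\\
&\partial_{\mathbf n}h=\partial_{\mathbf n}\Delta h=0\quad\mbox{on }\partial\Omega.\label{hbc}
\end{align}
Here $M(h)=h^n(1-h/4)^n$, and $P(h)=h^{1-n}M(h)F''(1-h/2)$ is smooth on $[0,4)$. We include the exact mobility in the leading term by setting
$$\widetilde{\mathcal L}_h:=\mathcal L_h+(M(h)-h^n)\Delta^2.$$
For small $r>0$, on $\{\varrho<6r\}$ we have $h_*\leq1$ and $|M(h_*)-h_*^n|\leq Cr^\beta\varrho^{4-\gamma}$. We fix $r$ so small that, in addition, $\overline{B_{6r}}\subset\Omega$ and, by a Neumann series, Lemma \ref{plane} remains true for
\begin{equation}
\mathcal L_{h_*}+\mathbf 1_{\{\varrho<6r\}}(M(h_*)-h_*^n)\Delta^2.\label{Lin}
\end{equation}
Let $Q_T=\Omega\times(-T,0)$ and $T_1=r^\gamma/\gamma$, so that $\ell<r$ in $Q_{T_1}$. For $1\leq j\leq5$ take $\chi_j\in C_c^\infty(B_{(j+1)r};[0,1])$ with $\chi_j=1$ on $B_{jr}$. Our approximate solution is
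$$\bar h:=\chi_4h_*+1-\chi_4.$$
In $Q_{T_1}$ it satisfies \eqref{hb} and $\bar h\leq1$. Let $\mathcal Z$ be the Banach space of the functions on $Q_{T_1}$ which satisfy \eqref{hbc} and $\|z\|:=\|z\|_{\lambda,Q_{T_1}}<\infty$. The embedding of $W^{4,1}_q$, used on cylinders of radius comparable to $\varrho$ and length comparable to $\varrho^\gamma$, gives
\begin{equation}
|D^jz|\leq C\|z\|\varrho^{\lambda-j},\qquad0\leq j\leq3.\label{emb}
\end{equation}

\begin{lem}\label{dom}
There exist $T_0\in(0,T_1)$ and a linear map $\mathcal G$ with values in $\mathcal Z$ such that $\widetilde{\mathcal L}_{\bar h}\mathcal Gf=f$ in $Q_{T_0}$ and $\|\mathcal Gf\|\leq C|f|_{\lambda-\gamma,Q_{T_0}}$.
\end{lem}
\begin{proof}
Let $|f|_{\lambda-\gamma,Q_{T_0}}\leq1$ and extend $f$ by zero. The constants below do not depend on $T_0$. Let $z_1$ be the solution with source $\chi_2f$ given by Lemma \ref{plane} for the operator \eqref{Lin}, which agrees with $\widetilde{\mathcal L}_{\bar h}$ on $B_{4r}\times(-T_1,0)$. The function
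$$f_2=\mathbf 1_{(-T_0,0)}\big((1-\chi_2)f-[\widetilde{\mathcal L}_{\bar h},\chi_3]z_1\big)$$
vanishes on $B_{2r}$ and is bounded in $L^q$. Put $\hat h=\chi_1(2x)+(1-\chi_1(2x))\bar h$. This function is bounded away from zero and equals $\bar h$ outside $B_r$. By (P2) we can solve $\widetilde{\mathcal L}_{\hat h}z_2=f_2$ in $Q_{T_1}$, with \eqref{hbc} and $z_2=0$ for $t\leq-T_0$. Then $z=\chi_3z_1+(1-\chi_1)z_2$ satisfies $\|z\|\leq C$ and
$$\widetilde{\mathcal L}_{\bar h}z=f-[\widetilde{\mathcal L}_{\bar h},\chi_1]z_2\quad\mbox{in }Q_{T_0}.$$
The commutator has order three and bounded coefficients supported in $\{r\leq|x|\leq2r\}$. Since $\|z_2\|_{L^q}\leq T_0\|\partial_tz_2\|_{L^q}$, interpolation shows that the last term has norm at most $CT_0^{1/4}$. For small $T_0$ a Neumann series removes it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $0<T<T_0$. Below, constants are independent of $T$, and $o(1)$ refers to $T\downarrow0$. We shall use that, for every $\tau>0$,
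\begin{equation}
|\varrho^{\lambda-\gamma+\tau}|_{\lambda-\gamma,Q_T}\leq C\sup_{0<R\leq C}R^\tau\min\{1,TR^{-\gamma}\}^{1/q}=o(1).\label{small}
\end{equation}
Let $\mathcal U$ be the closed convex set of all $u\in C(\overline{Q_T})^2$ such that $\|u(t)\|_{W^{1,\infty}}\leq\|u_0\|_{W^{1,\infty}}+1$ for all $t$.

\medskip
\textbf{Step 1. Moving coordinates}

Given $u\in\mathcal U$, solve $\bar x'=u(\bar x,t)$, $\bar x(-T)=0$. Then $|\bar x|\leq CT$. For small $T$ the map $\Theta_t(x)=x+\chi_5(x)\bar x(t)$ is a diffeomorphism of $\overline\Omega$. It is a translation on $B_{5r}$ and the identity near $\partial\Omega$. Write equation \eqref{heq} for $\tilde h=h\circ\Theta_t$ as $\mathcal P_u(\tilde h)=0$. It differs from \eqref{heq} in two respects. The velocity is replaced by
$$v=(D\Theta_t)^{-1}(u\circ\Theta_t-\chi_5\bar x'),\qquad|v|\leq C|x|.$$
In the divergence term, $\nabla$ is replaced by $(D\Theta_t)^{-\top}\nabla$, where $D\Theta_t-I$ vanishes on $B_{5r}$ and is $O(T)$ together with its space derivatives.

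\medskip
\textbf{Step 2. The order parameter for a given velocity}

On $B_{4r}$ the function $\bar h=h_*$ solves \eqref{tfe}. There, by \eqref{hb}, the drift, the correction $M(h)-h^n$ and the potential contribute to $\mathcal P_u(\bar h)$ terms of size
$$\varrho^{\beta-\gamma}\varrho^\gamma,\qquad\varrho^{\beta-\gamma}\varrho^\beta,\qquad\varrho^{n\beta-2}=\varrho^{\beta-\gamma}\varrho^{2-\beta},$$
respectively. The last one is the reason why we need $\beta<2$. Outside $B_{4r}$, $\mathcal P_u(\bar h)$ is bounded. Hence $|\mathcal P_u(\bar h)|\leq C\varrho^{\beta-\gamma+\alpha_0}$ and, since $\alpha<\alpha_0$, \eqref{small} gives
\begin{equation}
|\mathcal P_u(\bar h)|_{\lambda-\gamma,Q_T}=o(1).\label{err}
\end{equation}

Let $\mathcal B$ be the closed ball of radius $\eta$ in $\mathcal Z$. By \eqref{emb}, $|z|\leq\bar h/2$ for $z\in\mathcal B$ if $\eta$ is small. Set
$$\mathcal N_u(z)=\mathcal P_u(\bar h+z)-\mathcal P_u(\bar h)-\widetilde{\mathcal L}_{\bar h}z.$$
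For $z,z'\in\mathcal B$ and $\psi=z-z'$ we have
\begin{align*}
|\mathcal N_u(z)-\mathcal N_u(z')|\leq{}&C(\eta+T)\sum_{j\leq4}\varrho^{j-\gamma}|D^j\psi|+C\varrho^{\alpha_0}\sum_{j\leq3}\varrho^{j-\gamma}|D^j\psi|\\
&+C\varrho^{4-\gamma-\beta}(|D^4z|+|D^4z'|)|\psi|.
\end{align*}
To see this, integrate the derivative of $\mathcal P_u$ along the segment from $\bar h+z'$ to $\bar h+z$. Fourth derivatives of $z$ and $z'$ occur only multiplied by $M'\psi$, which gives the last term. Freezing the remaining coefficients at $\bar h$ and replacing $D\Theta_t$ by $I$ in the divergence term gives the first, by \eqref{emb}. What is left after subtracting $\widetilde{\mathcal L}_{\bar h}\psi$ has order at most three and carries one of the factors $\varrho^\gamma,\varrho^\beta,\varrho^{2-\beta}$ found above. This gives the second term.

We apply \eqref{emb} to $\psi$ in the last two terms, and then \eqref{small} to the second. The result is
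\begin{equation}
|\mathcal N_u(z)-\mathcal N_u(z')|_{\lambda-\gamma,Q_T}\leq(C\eta+o(1))\|z-z'\|.\label{lip}
\end{equation}
Choose first $\eta$ and then $T$ small. By \eqref{err}, \eqref{lip} and Lemma \ref{dom}, the map
$$z\mapsto-\mathcal G\big(\mathbf 1_{(-T,0)}(\mathcal P_u(\bar h)+\mathcal N_u(z))\big)$$
is a contraction of $\mathcal B$, uniformly in $u\in\mathcal U$. Let $z_u$ be its fixed point. Then $h_u=(\bar h+z_u)\circ\Theta_t^{-1}$ solves \eqref{heq}, \eqref{hbc} in $Q_T$, and $0<h_u\leq3/2$.

The map $u\mapsto z_u$ is continuous. Indeed, let $u_i\to u$ uniformly in $\mathcal U$. Then $\bar x_i\to\bar x$ in $C^1$, and $v_i\to v$ uniformly with $|v_i-v|\leq C\varrho$. Since $\alpha<\gamma$, it follows that $|\mathcal P_{u_i}(\bar h+z_u)-\mathcal P_u(\bar h+z_u)|_{\lambda-\gamma,Q_T}\to0$. The uniform contraction property gives $z_{u_i}\to z_u$.

\medskip
\textbf{Step 3. The coupled system}

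If $\varphi=1-h/2$, then $\mu\nabla\varphi=\nabla F(\varphi)-\frac14\Delta h\nabla h$. Accordingly, let $\mathcal Su$ be the solution to the Stokes problem with value $u_0$ at time $-T$ and force
$$f_u=-\tfrac14\Delta h_u\nabla h_u-(u\cdot\nabla)u.$$
By \eqref{hb} and \eqref{emb}, the first term is $O(\varrho^{2\beta-3})$ in the moving coordinates. As $\beta>3/2$, we have $\|f_u\|_{L^\infty}\leq C$. Extend $f_u$ by zero to a time interval of length one and use (P3). We find that $\mathcal Su$ and its gradient are H\"older continuous, uniformly in $u$ and $T$. Hence, for small $T$, $\mathcal S$ maps $\mathcal U$ into a compact subset of itself. If $u_i\to u$ in $\mathcal U$, then $f_{u_i}\to f_u$ weakly in $L^q$ by Step 2, and so $\mathcal Su_i\to\mathcal Su$ uniformly. Schauder's theorem provides a fixed point $u$.

With $\varphi=1-h_u/2$, the pair $[u,\varphi]$ is a strong solution on $[-T,0)$, and $\nabla u$ is bounded. On $(-T_0,-T)$ the function $z_u$ solves $\widetilde{\mathcal L}_{\bar h}z_u=0$, an equation whose coefficients are smooth on $\overline\Omega\times[-T_0,-T]$. By (P2), $\varphi_0:=\varphi(-T)$ belongs to $C^\infty(\overline\Omega)$. It takes its values in $[1/4,1)$.

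We finally shift time by $T$. Estimate \eqref{res1} follows from $|z_u|\leq\bar h/2$ and \eqref{hb}. Estimate \eqref{res2} follows from \eqref{emb} near $\bar x(t)$, and from the boundedness of all terms elsewhere. Since $F'(\varphi(\bar x(t),t))=O(|\log\ell|)$, we deduce \eqref{res3} from \eqref{res2} and \eqref{sy2}.
\end{proof}

\end{document}
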